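\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption A}
\newcommand{\R}{\mathbf R}
\newcommand{\A}{\boldsymbol A}
\newcommand{\B}{\boldsymbol B}
\newcommand{\J}{\boldsymbol J}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
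\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The Sobolev threshold for the Maxwell-Schr\"odinger equation]
{Sharp local well-posedness and non-uniqueness for the Maxwell-Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Cauchy problem for the Maxwell-Schr\"odinger equation in $\R^3$ is studied for electro-magnetic fields of finite energy and wave functions in $H^s$. The threshold of well-posedness is shown to be $s=5/8$. Above it the solution map for smooth data extends continuously. Below it there are arbitrarily small data with a continuum of solutions, each of which is a strong limit of smooth solutions.

\medskip\noindent
\textbf{Mathematics Subject Classification (2020):} 35Q40, 35Q55, 35Q61, 35A02.
\end{abstract}

\maketitle

\section{Introduction}

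The Maxwell-Schr\"odinger equation (\textbf{MS}) in $\R^{1+3}$ is the system
\begin{gather*}
i\partial_tu=(\cH(\A)+\phi)u,\qquad -\Delta\phi-\partial_t\Div\A=|u|^2,\\
\square\A+\nabla(\partial_t\phi+\Div\A)=\J(u,\A),
\end{gather*}
with $\cH(\A)=-(\nabla-i\A)^2$, $\J(u,\A)=2\Im\bar u(\nabla-i\A)u$ and $\square=\partial_t^2-\Delta$. It couples the wave function $u$ of a charged nonrelativistic particle to its own electro-magnetic potential $(\phi,\A)$. In the Coulomb gauge $\Div\A=0$ it takes the form (\textbf{MS-C})
\[
i\partial_tu=(\cH(\A)+\phi(u))u,\qquad \square\A=P\J(u,\A),
\]
where $\phi(u)=(-\Delta)^{-1}|u|^2$ and $P$ is the Helmholtz projection. The data $(u,\A,\partial_t\A)(0)$ are taken in
\[
X^{s,\sigma}=\{(u_0,\A_0,\A_1)\in H^s\oplus H^\sigma\oplus H^{\sigma-1};\ \Div\A_0=\Div\A_1=0\}.
\]
Every datum in $\bigcap_sX^{s,s}$ has a unique global solution which stays in this space \cite[Theorems 1.1, 1.2]{NW07}. We call these data and solutions \emph{smooth}.

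We ask how far the solution map for smooth data can be extended. For fields of finite energy, that is for $\sigma=1$, the next two theorems give the answer up to one endpoint.

\begin{theorem}\label{thm1}
Let $5/8<s\le1$ and $M>0$. There is $T>0$ such that the solution map of \textbf{\textup{MS-C}} for smooth data extends uniquely to a continuous map from the open ball of radius $M$ in $X^{s,1}$ to $C([0,T];X^{s,1})$. Its values solve \textbf{\textup{MS-C}}, and it is Lipschitz continuous for the norms of $X^{0,1/2}$ and $C([0,T];X^{0,1/2})$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $s<5/8$. There are data of arbitrarily small norm in $X^{s,1}$ for which \textbf{\textup{MS-C}} has a continuum of solutions in $C([0,1];X^{s,1})$, with pairwise different charge densities. Each of these solutions is the limit of a sequence of smooth solutions in the norm of $C([0,1];X^{s,1})$. Moreover, for no $T>0$ does the solution map for smooth data extend to a continuous map from a neighbourhood of $0$ in $X^{s,1}$ to $C([0,T];X^{s,1})$.
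\end{theorem}

\begin{remark}
(1) The solutions in Theorem \ref{thm2} can be taken in $C([0,1];X^{s,1})$ with $s>1/2$. All products in the equation are then defined in the ordinary way. Since the charge densities differ, the non-uniqueness does not come from the gauge.

(2) The case $s=5/8$ is left open.
\end{remark}

The first local theory is due to Nakamitsu-Tsutsumi \cite{NT}, whose method applies for $s=\sigma>5/2$. Guo-Nakamitsu-Strauss \cite{GNS} found global weak solutions in $X^{1,1}$. Nakamura-Wada \cite{NW05} set the aim of solving \textbf{MS-C} in the widest possible Sobolev space and reached $s\ge5/3$, $\sigma\ge4/3$; in \cite{NW07} they reached $s\ge11/8$, $\sigma>1$. Bejenaru-Tataru \cite{BT} proved well-posedness in $X^{1,1}$, where, as in Theorem \ref{thm1}, rough solutions are the unique limits of smooth ones. They also note \cite[Remark 2]{BT} that their argument gives local well-posedness in $X^{s,1}$ for $s>3/4$ and a priori bounds for $s>1/2$. The theorems above show that the threshold is neither of these numbers. In particular, uniqueness fails in a part of the range where a priori bounds hold.

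The exponent arises as follows. A wave packet of charge $m$ and speed $\lambda\gg1$ has $H^s$-norm $m^{1/2}\lambda^s$. A free Maxwell wave of amplitude $\mu^2/\lambda$ can act on it as a guide, which keeps its width at $1/\mu$ along a path of length $\lambda$. The energy of the guide is $\mu^4/\lambda$, so that $\mu=\lambda^{1/4}$ is allowed. The packet is faster than light and leaves a wake. On a second packet which follows in the same guide, the wake acts as a potential of size $m\lambda\mu=m\lambda^{5/4}$. This can be large exactly when $s<5/8$.

For Theorem \ref{thm1} we show that no field of finite energy does better than this guide. We cut space into cubes on which the product of the side length and the field energy is bounded. On each cube the Schr\"odinger flow obeys the estimates of the free flow, and few cubes are small. The resulting trilinear estimate (Proposition \ref{tri}) improves that of \cite{BT} by a factor of up to $\lambda^{1/4}$. The choice of cubes is in the spirit of Fefferman \cite{F}. Norms adapted to the magnetic flow were used in \cite{BT}, and differences were measured in $X^{0,1/2}$ in \cite{NW05,BT}.

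For Theorem \ref{thm2} we put a train of packets in one guide. A transverse oscillation of the first packet is amplified along the train by resonance. In accelerator physics this effect is known as cumulative beam breakup \cite{PB,BD}. We arrange infinitely many trains so that the last packet of each train kicks the first packet of the next slower one. A signal can then arrive in finite time from infinite frequency and infinite distance, without being visible in the data. Cascades from infinite frequency have been used to produce non-uniqueness for other equations by Christ \cite{C} and Coiculescu-Palasek \cite{CP}.

Section 2 collects estimates for free waves. Section 3 treats the linear magnetic Schr\"odinger equation, and Theorem \ref{thm1} is proved in Section 4. The remaining sections are independent of these three. We construct the data for Theorem \ref{thm2} in Section 5, estimate the packets in Section 6 and the remainder in Section 7, and follow the signal in Section 8.

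The following notation is used throughout. The norm of a space $X$ is $\|\cdot\,;X\|$, that of $L^p(\R^3)$ is $\|\cdot\|_p$, and that of $L^2(\R^{1+3})$ is $\|\cdot\|$. We write $a\lesssim b$ for $a\le Cb$ and $a\simeq b$ for $a\lesssim b\lesssim a$. Also $\la a\ra=(1+|a|^2)^{1/2}$, $a\vee b=\max(a,b)$ and $a\wedge b=\min(a,b)$. The solution of $\square\Psi=f$ with zero data at $t=0$ is $\square^{-1}f$.

\section{Preliminaries}

In Sections 2--4 the letters $\lambda,\mu,\nu,R,L$ denote dyadic numbers $\ge1$, and $S_\lambda$ are the inhomogeneous Littlewood-Paley projections. A function has \emph{frequency} $\lambda$ if its Fourier transform in $x$ is supported in $\lambda/8\le|\xi|\le8\lambda$ (in $|\xi|\le8$ if $\lambda=1$). Subscripts indicate frequencies. We fix a small $\delta>0$ and put $b=1/2+\delta$, $b'=1/2-2\delta$. An exponent $a+$ is one which can be taken arbitrarily close to $a$ if $\delta$ is small.

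The first lemma is a special case of \cite[Lemma 2.1]{NW05}.

\begin{lemma}\label{hartree}
Let $1/2<s\le1$ and $0\le s'\le9/8$. The map $(u_1,u_2,u_3)\mapsto u_3(-\Delta)^{-1}(u_1u_2)$ is bounded from $H^s\times H^s\times H^{s'}$ to $H^{s'}$, and from $L^2\times H^s\times H^s$ to $L^2$.
\end{lemma}

We use the restriction norms
\begin{gather*}
\|B;W^{\sigma,\beta}\|=\|\la\xi\ra^\sigma\la|\tau|-|\xi|\ra^\beta\hat B\|,\qquad
\|u;X\|=\sum_LL^{1/2}\|1_{\la\tau+|\xi|^2\ra\simeq L}\,\hat u\|;
\end{gather*}
see \cite{GTV} for the standard properties of such spaces. Splitting the sum at the optimal $L$ gives
\begin{equation}\label{carlson}
\|u;X\|^2\lesssim\|u\|\,(\|u\|+\|(i\partial_t+\Delta)u\|).
\end{equation}
Let $\{\chi^q\}$ be a smooth partition of unity indexed by the unit lattice cubes $q$, with $\chi^q$ supported in the double of $q$.

\begin{lemma}\label{loc}
Let $0\le\sigma,\beta\le1$. For any set $I$ of unit cubes,
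\[
\Bigl\|\sum_{q\in I}\chi^qB;W^{\sigma,\beta}\Bigr\|^2\lesssim\sum_{q\in I}\|\chi^qB;W^{\sigma,\beta}\|^2\lesssim\|B;W^{\sigma,\beta}\|^2 .
\]
Functions of $x$ which are bounded with all derivatives are multipliers of $W^{\sigma,\beta}$.
\end{lemma}

\begin{proof}
$W^{\sigma,\beta}$ is the sum of the two spaces with weights $\la\xi\ra^\sigma\la\tau\pm\la\xi\ra\ra^\beta$. The commutator of $\la\nabla\ra$ with a function as in the statement is bounded on $L^2$ and $H^1$, and its kernel decays rapidly off the diagonal. Hence, for $\sigma,\beta\in\{0,1\}$, multiplication is bounded, and so are $B\mapsto(\chi^qB)_q$ and $(B_q)_q\mapsto\sum\tilde\chi^qB_q$ with the $\ell^2$-norm in $q$. Here $\tilde\chi^q$ is a cutoff with $\tilde\chi^q\chi^q=\chi^q$. The general case follows by interpolation.
\end{proof}

\begin{lemma}\label{free}
Let $\|B_\mu;W^{0,b}\|$, $\|u_\nu;X\|$, $\|v_\lambda;X\|\le1$, and let $u_\nu,v_\lambda$ vanish for $|t|\ge2$. Then
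\[
\|B_\mu u_\nu\|\lesssim(\mu\wedge\nu)\nu^{-1/2},\qquad
\Bigl|\iint B_\mu u_\nu\bar v_\lambda\,dx\,dt\Bigr|\lesssim\lambda^{-1/2+}\quad\text{if }\nu\le\lambda .
\]
\end{lemma}

\begin{proof}
Each factor is an absolutely convergent superposition of free solutions multiplied by $e^{i\tau t}$. For $\nu\lesssim1$ the first estimate is Bernstein's inequality. For $\nu\gg1$ it follows from Schwarz's inequality, because $\int\delta(\tau-|\xi-k|^2\mp|k|)\,dk\lesssim(\mu\wedge\nu)^2/\nu$ when the integral is restricted to $|k|\lesssim\mu$, $|\xi-k|\simeq\nu$.

For $\mu\gtrsim\lambda$ the second estimate is due to Bejenaru-Herr \cite[Section 3.2]{BH}. They prove that the product of a Schr\"odinger function and a half wave or its conjugate is bounded, locally in time, from $X^S_{s,1/2,1}\times X^{W+}_{\sigma,1/2,1}$ to $X^S_{s,-1/2,1}$, if $s>0$, $\sigma>-1/2$, $\sigma\le s\le\sigma+1$ and $\sigma-2s<-1/2$. Here $X^S_{0,1/2,1}$ is our $X$ at a fixed frequency. Take $s=\sigma+1/2>0$ small.

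Now let $\mu\ll\lambda$, so that $\nu\simeq\lambda\gg1$. Replacing $|k|$ by $\varphi(k)=(C_0^2+|k|^2)^{1/2}$, with $C_0$ a large constant, gives an equivalent norm on $W^{0,b}$. So it suffices to show $\|I\|_2^2\lesssim\lambda^{-1}\|f\|_2^2\|h\|_2^2$, uniformly in $\tau$, for
\[
I(k)=\int f(\xi)h(\xi+k)\,\delta\bigl((2\xi+k)\cdot k\mp\varphi(k)-\tau\bigr)\,d\xi .
\]
Here $f,h\ge0$ are supported in $|\xi|\simeq\lambda$, and we may assume that both supports lie in one narrow cone. Write $I(k)^2$ as an integral over $(\xi,\xi')$. By symmetry and the inequality between geometric and arithmetic means, the four factors may be replaced by $f(\xi)^2h(\eta)^2$ with $\eta=\xi'+k$. Taking the sum and the difference of the two constraints, it remains to prove
\[
\int\delta(|k|^2-k\cdot c)\,\delta(p\cdot k\mp\varphi(k)-\tau)\,dk\lesssim\lambda^{-1},\qquad c=\eta-\xi,\quad p=\xi+\eta .
\]
We have $|c|\lesssim\lambda\simeq|p|$. Put $k=(c+|c|\theta)/2$ with $\theta\in S^2$. Then the integral is a constant times $|p|^{-1}\int\delta(\theta\cdot p/|p|+\epsilon(\theta)-\tau')\,d\theta$, where the first and second derivatives of $\epsilon$ are $O(\lambda^{-1}+C_0^{-1})$. The only critical points of such a perturbation of the height function are a nondegenerate maximum and a nondegenerate minimum. Hence the last integral is bounded.
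\end{proof}

\section{Estimates for the linear magnetic Schr\"odinger equation}

Let $\A,\A'\in W^{1,b}$ be real, divergence free and supported in $|t|\le1$. By Lemma \ref{loc} the numbers $e_q=\|\chi^q\A;W^{1,b}\|^2+\|\chi^q\A';W^{1,b}\|^2$ satisfy $\sum e_q\le E$ for some finite $E$. In this section constants may depend on $E$.

Let $\tilde S_\lambda$ be a smooth real multiplier which maps into functions of frequency $\lambda$ and has symbol $1$ for $\lambda/4\le|\xi|\le4\lambda$. Put $\A_{\ll\lambda}=\sum_{\mu\le\lambda/100}S_\mu\A$ and
\[
\cB_\lambda=\tilde S_\lambda(2i\A_{\ll\lambda}\cdot\nabla)\tilde S_\lambda .
\]
This operator is self-adjoint, and $\|\A_{\ll\lambda}\|_\infty\lesssim\lambda^{1/2}$. The unitary propagator $U_\lambda(t)$ of $-\Delta+\cB_\lambda$ preserves the functions of frequency $\lambda$. For such functions we put
\[
\|w;\cS_\lambda^\beta\|=\|U_\lambda(t)^{-1}w;H^\beta(\R;L^2)\| .
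\]
The same objects are defined with $\A'$, and \emph{each Schr\"odinger factor below may refer to either potential}.

A dyadic cube $Q$ of side $R$ is \emph{good} if $R\sum_{q\subset9Q}e_q\le E$. Every unit cube is good. Since the cubes $9Q$ have bounded overlap, only $O(R)$ cubes of side $R$ are not good. Let $\chi_Q$ be a standard cutoff which equals $1$ on $3Q$ and is supported in $4Q$, and put $\varpi_Q=\la\dist(x,Q)/R\ra^{-10}$. For $w$ of frequency $\lambda$ which vanishes for $|t|\ge2$, put $F=(i\partial_t+\Delta-\cB_\lambda)w$ and
\[
N(w)^2=\|w\|(\|w\|+\|F\|)+\sup_{R\le\lambda^{1/2}}\sup_Q\frac\lambda R\|\varpi_Qw\|^2 .
\]

\begin{lemma}\label{cube}
Let $R\le\lambda^{1/2}$ and let $Q$ run over the good cubes of side $R$. Then
\[
\sup_Q\|\chi_Qw;X\|^2+\frac R\lambda\sum_Q\|\chi_Qw;X\|^2\lesssim\lambda^{0+}N(w)^2 .
\]
On the left $w$ may be replaced by $K*w$, for any measure $K$ on $\R^3$ with $\int\la\lambda h\ra\,d|K|(h)\lesssim1$.
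\end{lemma}

\begin{proof}
Put $y=\|\chi_Qw;X\|$. The commutator $[\tilde S_\lambda,\chi_Q]$ has norm $O(1/\lambda R)$ and a rapidly decaying kernel. Hence $\|[\Delta-\cB_\lambda,\chi_Q]w\|\lesssim(\lambda/R)\|\varpi_Qw\|$. In $\cB_\lambda\chi_Qw$ we may replace $\A$ by $\sum_{q\subset9Q}\chi^q\A$, at the cost of $O(\|\chi_Qw\|)$. As $Q$ is good, Lemmas \ref{loc} and \ref{free} bound the resulting term by $\lambda^{1/2+}R^{-1/2}y$. By \eqref{carlson},
\[
y^2\lesssim\|\chi_Qw\|\Bigl(\frac\lambda R\|\varpi_Qw\|+\|\chi_QF\|+\lambda^{1/2+}R^{-1/2}y\Bigr).
\]
Therefore $y^2\lesssim\lambda^{0+}(\lambda/R)\|\varpi_Qw\|^2+\|\chi_Qw\|\|\chi_QF\|$, which gives the claim. The same proof applies to translates of $w$ by $|h|\le1/2$. For larger $h$ we use the trivial bound $\sum_Q\|\chi_Qw(\cdot-h);X\|^2\lesssim\lambda^{3/2}N(w)^2$, which follows from \eqref{carlson}.
\end{proof}

\begin{lemma}\label{cond}
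Let $\|B_\mu;W^{0,b}\|$, $N(u_\nu)$, $N(v_\lambda)\le1$. Then
\begin{gather}
\|B_\mu u_\nu\|\lesssim(\mu\wedge\nu)\nu^{-1/2+},\label{bil}\\
\Bigl|\iint B_\mu u_\nu\bar v_\lambda\,dx\,dt\Bigr|\lesssim(\mu\wedge\nu^{1/4})\lambda^{-1/2+}\qquad(\nu\le\lambda).\label{tril}
\end{gather}
The Schr\"odinger factors may be convolved with measures as in Lemma \ref{cube}.
\end{lemma}

\begin{proof}
Multiplication by the cutoffs below spreads frequencies only by rapidly decaying tails, which we sum by Lemma \ref{free} and omit. For \eqref{bil} write $B_\mu u_\nu=\sum_q(\chi^qB_\mu)(\chi_qu_\nu)$. Apply Lemma \ref{free} to each term and sum in $\ell^2$ by Lemmas \ref{loc} and \ref{cube}. Applied to $B_\mu v_\lambda$, \eqref{bil} gives the bound $\mu\lambda^{-1/2+}$ in \eqref{tril}.

For the other bound, partition $\R^3$ into the maximal good cubes of side at most $\nu^{1/2}$. A maximal cube of side $R\le\nu^{1/2}/2$ has a parent which is not good, so there are $O(R)$ of them. For the cubes of the largest side we use the second term in Lemma \ref{cube}. Together,
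\[
\sum_Q\|\chi_Qu_\nu;X\|^2\lesssim\nu^{1/2+},\qquad\sup_Q\|\chi_Qv_\lambda;X\|\lesssim\lambda^{0+}.
\]
Put $B_Q=\sum_{q\subset Q}\chi^qB_\mu$. The integral equals $\sum_Q\iint B_Q(\chi_Qu_\nu)(\chi_Q\bar v_\lambda)$, and $\sum\|B_Q;W^{0,b}\|^2\lesssim1$. Lemma \ref{free} and Schwarz's inequality in $Q$ give $\nu^{1/4}\lambda^{-1/2+}$.
\end{proof}

Fix $\eta\in C_0^\infty(-2,2)$ with $\eta=1$ on $[-1,1]$.

\begin{lemma}\label{smoothing}
If $f$ has frequency $\lambda$, then $N(\eta U_\lambda f)\lesssim\|f\|_2$.
\end{lemma}

\begin{proof}
We may assume $\|f\|_2=1$ and $\lambda\gg1$. Put $w=U_\lambda f$ and $N=N(\eta w)<\infty$. For $1\le j\le3$ and $c\in\R$ let $a=\arctan(x_j-c)$, $G=-i(a\partial_j+\partial_ja)/2$ and $m^2=\int_{-2}^2\int a'|\partial_jw|^2$. Integrating $\partial_t\la Gw,w\ra$ over $[-2,2]$ gives
\[
m^2\lesssim\lambda+\Bigl|\int\la[\cB_\lambda,G]w,w\ra\,dt\Bigr| .
\]
We have $\|[\tilde S_\lambda,G]w\|_2\lesssim\lambda^{-1}(\|a'^{1/2}\partial_jw\|_2+1)$. So the terms containing this commutator are $O(\lambda^{1/2}(m+1))$. Further
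\[
i[\A_{\ll\lambda}\cdot\nabla,G]=(\A_{\ll\lambda})_j(a'\partial_j+a''/2)-a\,\partial_j\A_{\ll\lambda}\cdot\nabla .
\]
The first part again contributes $O(\lambda^{1/2}(m+1))$. Since $a\,\partial_j\A_{\ll\lambda}$ is bounded in $W^{0,b}$, \eqref{tril} shows that the second part contributes $O(\lambda^{3/4+}N^2)$. Thus $m^2\lesssim\lambda+\lambda^{3/4+}N^2$, uniformly in $j$ and $c$.

We have $\lambda\|\varpi_Q\eta w\|\lesssim\sum_j\|\varpi_Q\eta\partial_jw\|$. For each $j$, the function $\varpi_Q^2$ is bounded by a combination of the functions $a'$ whose coefficients have sum $O(R)$. Hence $N^2\lesssim1+\lambda^{-1/4+}N^2$, and the lemma follows.
\end{proof}

\begin{proposition}\label{tri}
The estimates \eqref{bil} and \eqref{tril} hold for $B_\mu$, $\eta u_\nu$, $\eta v_\lambda$ when $B_\mu,u_\nu,v_\lambda$ have norm at most $1$ in $W^{0,b}$, $\cS_\nu^b$, $\cS_\lambda^b$. For any one of the factors $b$ may be replaced by $b'$.
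\end{proposition}

\begin{proof}
Suppose that $U_\lambda^{-1}w$ has time frequencies $O(L)$. Lemma \ref{smoothing} and Minkowski's inequality give $N(\eta w)\lesssim L^{1/2}\|w\|$. Since $b>1/2$, the first assertion follows from Lemma \ref{cond} by summation over $L$. If $b$ is replaced by $0$ for one factor, the estimates hold with a loss of a fixed power of $\nu$, respectively $\lambda$, by Bernstein's inequality. Interpolation gives the second assertion.
\end{proof}

\section{Well-posedness for $s>5/8$}

Let $0<T\le1/2$. For functions on $[0,T]$ put
\[
\|u;\cS^s\|^2=\sum_\lambda\lambda^{2s}\inf\|u_\lambda;\cS_\lambda^b\|^2,\qquad
\|f;\cN^s\|^2=\sum_\lambda\lambda^{2s}\|1_{[0,T]}S_\lambda f;\cS_\lambda^{-b'}\|^2 ,
\]
where $u_\lambda$ runs over the extensions of $S_\lambda u$ of frequency $\lambda$. The first norm dominates that of $L^\infty H^s$, and the second is dominated by that of $L^2H^s$. Recall that $1_{[0,T]}$ is a multiplier of $H^{b'}(\R)$. It maps $H^{-b'}(\R)$ to $H^{b-1}(\R)$ with norm $O(T^\delta)$.

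\begin{lemma}\label{lin}
Let $0\le s\le9/8$, and let $u\in C^1([0,T];H^\infty)$ solve $i\partial_tu=\cH(\A)u+f$ with $\A\in C([0,T];H^\infty)$. If $T\le T(E)$, then
\[
\|u;\cS^s\|\le C\|u(0);H^s\|+CT^\delta\|f;\cN^s\| ,
\]
where $C$ is independent of $E$.
\end{lemma}

\begin{proof}
We have $(i\partial_t+\Delta-\cB_\lambda)S_\lambda u=S_\lambda f+F_\lambda$, where
\[
F_\lambda=2i[S_\lambda,\A_{\ll\lambda}]\cdot\nabla u+2iS_\lambda\bigl((\A-\A_{\ll\lambda})\cdot\nabla u\bigr)+S_\lambda(|\A|^2u).
\]
Insert $u=\sum u_\nu$ and test against $v$ with $\|v;\cS_\lambda^{b'}\|=1$. Let $l=\nu\wedge\lambda$ and $h=\nu\vee\lambda$. We claim that $u_\nu$ contributes $O(l^{5/4}h^{-3/2+}\|u_\nu;\cS^b_\nu\|)$.

In the first term $\nu\simeq\lambda$. The commutator is an average of products of translates of $\lambda^{-1}\nabla\A_{\ll\lambda}$ and $\nabla u_\nu$ by $O(1/\lambda)$, so \eqref{tril} gives $\lambda^{-1/4+}$. In the second term $\A$ has frequency $\simeq h$. As $\Div\A=0$, we can move the derivative to the Schr\"odinger factor of frequency $l$, and \eqref{tril} gives $h^{-1}l^{5/4}h^{-1/2+}$. In the third term we pair one $\A$ with each Schr\"odinger factor and use \eqref{bil}. If $l\ll h$, one $\A$ has frequency $\gtrsim h$, and we pair it with the factor of frequency $l$. This gives $h^{-1}l^{1/2+}h^{-1/2+}$, and the claim is proved.

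By Schur's test and the linear estimate in $H^b(\R)$, the terms $F_\lambda$ contribute $C(E)T^\delta\|u;\cS^s\|$. This is finite and can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{A priori bounds.} Let $(u,\A)$ be a smooth solution with data of norm less than $M$. We extend $\A$ from $[0,T]$ by solving $\square\A=1_{[0,T]}P\J$ and cutting off smoothly to $|t|\le1$. The $W^{1,b}$-norm of this extension is continuous in $T$. Suppose that it is at most $C_1M$, and that the same holds for $\|u;L^\infty H^s\|$. For $T\le T(M)$, Lemmas \ref{hartree} and \ref{lin} give
\begin{equation}\label{linv}
\|v;\cS^{s'}\|\le C\|v(0);H^{s'}\|\qquad(0\le s'\le9/8)
\end{equation}
for all smooth solutions of $i\partial_tv=(\cH(\A)+\phi(u))v$, and in particular for $v=u$.

To estimate $P\J$ we test against a divergence free $\B$ of norm $1$ in $W^{-1/8,b'}$. Let $\nu\le\lambda$ be the frequencies of the two Schr\"odinger factors. In the quadratic term we put the derivative on the factor of frequency $\nu$. Then \eqref{tril} gives $C(M)\lambda^{1/8}\nu^{5/4}\lambda^{-1/2+}(\nu\lambda)^{-s}$. In the cubic term let $\A$ have frequency $\mu$, so that $\B$ has frequency $O(\lambda+\mu)$. Pairing $\B$ with $u_\nu$ and $\A$ with $u_\lambda$, we obtain from \eqref{bil} the bound $C(M)(\lambda+\mu)^{-7/8}(\nu\lambda)^{1/2-s+}$. Both bounds are summable. By the linear estimate for $\square$, the Duhamel term $\A^D$ of $\A$ satisfies
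\begin{equation}\label{duh}
\|\A^D;W^{9/8,b}\|+\|\partial_t\A^D;W^{1/8,b}\|\le C(M)T^\delta .
\end{equation}
If $C_1$ is large, a continuity argument now shows that \eqref{linv} and \eqref{duh} hold up to a time $T(M)$.

\emph{Differences.} Let $(u',\A')$ be a second such solution. Let $\B$ be divergence free, and let $\B$, $f$, $v$ have norm $1$ in $W^{1/2,b}$, $\cS^s$, $\cS^0$, where $b$ may be replaced by $b'$ for one of them. By \eqref{tril}, the dyadic pieces of $\iint\bar v\,\B\cdot\nabla f$ are bounded by
\begin{equation}\label{key}
\mu^{-1/2}\,\nu\,(\mu\wedge\nu^{1/4})\lambda^{-1/2+}\nu^{-s}\le\nu^{9/8-s}\lambda^{-1/2+}\le\lambda^{5/8-s+}.
\end{equation}
Here $\mu\lesssim\lambda$ is the frequency of $\B$, and $\nu\le\lambda$ are those of the other two factors. This is summable since $s>5/8$. By \eqref{bil}, the products $\B f$, $\A v$ and $\A'v$ are bounded in $L^2([0,T]\times\R^3)$.

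The equation for $u-u'$ has the right-hand side
\[
2i(\A-\A')\cdot\nabla u'+(\A-\A')\cdot(\A+\A')u'+\phi(u)u-\phi(u')u' .
\]
Put $d=\|u-u';\cS^0\|+\|\A-\A';W^{1/2,b}\|$. The bounds just proved and Lemma \ref{hartree} show that this expression is at most $C(M)d$ in $\cN^0$. By duality the same bounds show that $1_{[0,T]}P(\J-\J')$ is at most $C(M)d$ in $W^{-1/2,-b'}$. After decreasing $T(M)$ we obtain the Lipschitz estimate in $X^{0,1/2}$ for smooth solutions.

\emph{Continuity.} Consider smooth data which range over a precompact subset of the ball. Split $u_0$ into frequencies below and above $\lambda$, and apply \eqref{linv} to the two parts with $s'=9/8$ and $s'=s$. It follows that the high frequency tails of $u(t)$ are uniformly small in $H^s$. By \eqref{duh} the same is true of $(\A,\partial_t\A)(t)$ in $H^1\oplus L^2$. Together with the Lipschitz estimate, this shows that Cauchy sequences of smooth data in $X^{s,1}$ give Cauchy sequences in $C([0,T];X^{s,1})$. The continuous extension therefore exists. Its values are solutions, because for $s>1/2$ all nonlinear terms are continuous on $X^{s,1}$ with values in distributions.
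\end{proof}

\section{The data for $s<5/8$}

It suffices to prove Theorem \ref{thm2} for $1/2<s<5/8$. From now on $\lambda,\mu,\nu,b$ have a new meaning. We work in the Lorenz gauge $\partial_t\phi+\Div\A=0$. With $\cA=(\phi,\A)$ the equation becomes
\begin{equation}\label{MSL}
(i\partial_t+\Delta)u=\cM(\cA)u,\qquad\square\cA=\cJ(u,\A),
\end{equation}
where $\cM(\cA)=2i\A\cdot\nabla+|\A|^2+\phi-i\partial_t\phi$ and $\cJ=(|u|^2,\J)$. The equation is invariant under the reflection $x_3\mapsto-x_3$. Superscripts $\pm$ denote the even and odd parts of a function or a vector field under this reflection.

\subsection*{Parameters}
Let $N\ge10$ be a large absolute constant, to be fixed in Lemma \ref{trunc}. Let $\varepsilon>0$ be small in terms of $N$ and $s$. Let $K$ be the least integer with $K\ge3/(4\varepsilon)$ and $K\equiv3\pmod4$, and let $k$ be the least even integer with $k\ge1/\varepsilon$. Put $\Gamma=4^{(8K+81)/\varepsilon}$. Finally, $\lambda_0$ is taken large. To each \emph{level} $n\ge0$ we attach the numbers
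\begin{gather*}
\lambda=\lambda_0\Gamma^n,\quad g=\lambda^\varepsilon,\quad\Lambda=g^N,\quad\mu=\lambda^{1/4}\Lambda^{-2},\quad\nu=g\mu,\quad\Omega=2\mu^2,\\
D=g/\mu,\quad\varrho=10\Lambda D,\quad m=2\pi g^4/(\lambda\mu),\quad\vartheta=mg^{K-1/4}.
\end{gather*}
The index $n$ is written only when needed.

Constants in $\lesssim$ and $O(\cdot)$ may depend on $\varepsilon$. They do not depend on $n$, $\lambda_0$, or the parameters $n_*,b$ introduced below. We write $a\preceq a'$ or $a=O^*(a')$ if $|a|\lesssim g^ca'$ with $c$ \emph{independent of $\varepsilon$}. We take $\varepsilon$ so small that $g^c\le\lambda^{1/1000}$ for the finitely many $c$ which occur. Up to such factors,
\[
\mu,\nu\approx\lambda^{1/4},\quad D,\varrho\approx\lambda^{-1/4},\quad m\approx\lambda^{-5/4},\quad\vartheta\approx\lambda^{-1/2},\quad g^K\approx\lambda^{3/4}.
\]
Let $T_n$ be the multiple of $2\pi/\Omega_n$ nearest to $4^{-n-1}$. By the choice of $\Gamma$,
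\begin{equation}\label{Tn}
T_n^{-8K-81}\lesssim g_n .
\end{equation}

\subsection*{Geometry}
Put $e_n=(\cos\vartheta_n,\sin\vartheta_n,0)$, $e_n^\perp=(-\sin\vartheta_n,\cos\vartheta_n,0)$ and $v_n=\lambda_ne_n$. Define
\begin{gather*}
q_0=(0,-\lambda_0,0),\quad q_{n+1}=q_n-T_nv_n,\\
t_n=\sum_{i>n}(T_i+KD_i+\mu_{i-1}^{-1})\quad(n\ge0),\qquad t_{-1}=1 .
\end{gather*}
Then $t_n$ is close to $T_n/3$ for $n\ge0$. Level $n$ consists of $K+1$ \emph{packets} $p=(n,j)$, $0\le j\le K$, with centres
\[
x_p(t)=q_{n+1}+(t-t_n-jD_n)v_n,\qquad0\le t\le1 .
\]
Thus the last packet of level $n+1$ passes $q_{n+1}$ at time $t_n-1/\mu_n$, and the first packet of level $n$ passes it at time $t_n$.

For each packet we use the moving coordinates $x=x_p(t)+y_1e+y_2e^\perp+y_3(0,0,1)$, and we write $y_\perp=(y_2,y_3)$. Put
\begin{gather*}
\cD=(\partial_1,\nu^{-1}\partial_2,\nu^{-1}\partial_3),\qquad Y=(y_1,\nu y_2,\mu^2\nu^{-1}y_3),\\
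|w|_i=\sum_{|\alpha|+|\beta|\le i}\|Y^\alpha\cD^\beta w\|_2,\qquad\|f;C^i\|=\max_{|\alpha|\le i}\|\cD^\alpha f\|_\infty .
\end{gather*}
Since $\vartheta\nu\ll1$, the norms $C^i$ of consecutive levels are equivalent. The \emph{box} of $p$ is $\{\max|Y_i|\le3\Lambda\}$. Let $\chi=\chi_p$ be a standard even cutoff which equals $1$ for $\max|Y_i|\le\Lambda$ and vanishes for $\max|Y_i|\ge2\Lambda$. The \emph{tube} $\cT_n$ is the $10$-neighbourhood of the segment $\{q_{n+1}+av_n;\ -T_n\le a\le2\}$.

\begin{lemma}\label{geom}
\textup{(1)} $\lambda_n^{1/3}\le|x|\lesssim\lambda_n$ on $\cT_n$, and $\dist(\cT_n,\cT_{n'})\ge\lambda_{n'}^{1/3}$ for $n'\ge n+2$. The initial centres of any level $n'\ne n$ have distance at least $(\lambda_n\vee\lambda_{n'})^{1/3}$ from $\cT_n$.

\textup{(2)} Put $\omega_1=\la x\ra$ and $\omega_2=\la x\ra+\lambda_0t^{-\log_4\Gamma}$. On the boxes of level $n$ we have $\omega_1\gtrsim\lambda_nT_n$ for $t\le t_{n-1}$, and $\omega_2\gtrsim\lambda_nT_n$ for all $t$. Moreover $\omega_2\lesssim\lambda_n+\omega_1$ everywhere for $t\ge t_{n-1}$.
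\end{lemma}

\begin{proof}
The signed distance from the axis of $\cT_{n'}$ is $(x-q_{n'})\cdot e_{n'}^\perp$. For $i<n'$, the segment from $q_{i+1}$ to $q_i$ increases it by $T_i\lambda_i\sin(\vartheta_i-\vartheta_{n'})$. These numbers are $\approx\lambda_i^{1/2}$ and grow by a large factor as $i$ increases. So on $\cT_n$, $n\le n'-2$, the term $i=n'-1$ dominates. The same computation applies to the origin and to the initial centres. This proves (1).

For $n\ge1$ the first coordinate of $q_n$ lies between $-2\lambda_{n-1}T_{n-1}$ and $-\lambda_{n-1}T_{n-1}/2$. Hence $|x_1|\gtrsim\lambda_nT_n$ on the boxes unless $t_{n-1}<t<t_{n-1}+T_n$. For such $t$ we have $\lambda_0t^{-\log_4\Gamma}\simeq\lambda_n$. For $n=0$ we have $|x_2|\gtrsim\lambda_0$. This proves (2).
\end{proof}

\subsection*{Guides}
Let $\tau=t-t_n-e\cdot(x-q_{n+1})/\lambda$, so that packet $j$ is centred at $\tau=jD$. On functions of $(\tau,y_\perp)$ we have $\square=\beta^2\partial_\tau^2-\Delta_\perp$, where $\beta^2=1-\lambda^{-2}$. Take $h\in C_0^\infty(-1/2,1/2)$ with $h(a)=a^2$ for $|a|\le1/4$. Put $\gamma_j=(g^3/4)\sum_{l=1}^jl^{-3}$ and
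\[
F_0=\nu^4y_2^2+\mu^4y_3^2+\beta^{-2}(\nu^4+\mu^4)\tau^2+\sum_{j=0}^K\sum_\pm\gamma_j\,h\Bigl(\frac{\tau-jD\pm\beta y_3}D\Bigr).
\]
Then $\square F_0=0$.

\begin{lemma}\label{guide}
There is a smooth even solution $\cA^g_n=(\phi^g_n,\A^g_n)$ of $\square\cA=0$, $\partial_t\phi+\Div\A=0$, which is supported in $\cT_n$ for $0\le t\le1$ and satisfies
\[
\|(\A^g_n,\partial_t\A^g_n);H^1\oplus L^2\|\lesssim g^6\Lambda^{-2},\qquad
\|\cA^g_n;C^{2k}\|+\nu^{-1}\|\partial_t\cA^g_n;C^{2k}\|\preceq\lambda^{-1/2}.
\]
Where $-T_n/2\le e\cdot(x-q_{n+1})/\lambda\le5/4$, it equals $(1-\lambda^2)^{-1}(1,v)F(\tau,y_\perp)$. The function $F$ vanishes for $|y_\perp|\ge2|\tau|+2\varrho$ and equals $F_0$ on the boxes of level $n$.
\end{lemma}

\begin{proof}
$F_0$ has an explicit even primitive in $\tau$ which solves the wave equation. Multiply its Cauchy data at $\tau=0$ by a radial cutoff which equals $1$ for $|y_\perp|\le\varrho$ and vanishes for $|y_\perp|\ge2\varrho$. Let $\Pi_1(\tau,y_\perp)$ be the resulting wave, and put $F=\partial_\tau\Pi_1$. The assertions on $F$ follow from the finite speed of propagation. By the energy identity in two dimensions, $\|\nabla_{\tau,y_\perp}F;L^2(\R^2)\|\lesssim\nu^4\varrho^2\simeq g^6\Lambda^{-2}\lambda^{1/2}$, and each further derivative costs at most $\mu$.

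Now multiply the Cauchy data of $\lambda(1-\lambda^2)^{-1}\Pi_1$ at $t=0$ by a cutoff in $e\cdot(x-q_{n+1})/\lambda$ which equals $1$ on $[-3T_n/4,3/2]$ and is supported in $[-T_n,2]$. Let $\Pi$ be the resulting wave in $\R^{1+3}$, and put $\cA^g_n=(-e\cdot\nabla\Pi,\,e\,\partial_t\Pi)$. The gauge condition holds identically. The first bound follows from the energy identity, because the tube has length $O(\lambda)$. For the second we use the local energy inequality on unit pieces of the tube and Sobolev's inequality for $\cD$.
\end{proof}

\subsection*{The data}
Let $W(\tau)=\sin(\tau|\nabla_\perp|)/|\nabla_\perp|$ be the wave propagator in two dimensions. Its kernel is $(2\pi)^{-1}(\tau^2-|y_\perp|^2)^{-1/2}$ on $|y_\perp|<\tau$. Put
\begin{gather*}
\psi=(\mu\nu/\pi)^{1/2}e^{-(\nu^2y_2^2+\mu^2y_3^2)/2},\qquad w^0(t)=\psi\cdot e^{it\partial_1^2}\pi^{-1/4}e^{-y_1^2/2},\\
V_j^0=F_0(jD,y_\perp)-m\lambda\sum_{l=1}^jW(lD)\psi^2,\qquad H_j=-\Delta+V_j^0-E_j ,
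\end{gather*}
where $E_j=\la(-\Delta_\perp+V^0_j)\psi,\psi\ra$. To a function $w_p(t,y)$ we associate
\[
u_p=m^{1/2}e^{i(v\cdot x/2-\lambda^2t/4-E_jt)}w_p .
\]
Then \eqref{MSL} for $u_p$ reads $i\partial_tw_p=(-\Delta+2i\A\cdot\nabla+V-E_j)w_p$, where
\begin{equation}\label{V}
V=\phi-v\cdot\A+|\A|^2-i\partial_t\phi .
\end{equation}

Fix $n_*\ge1$ and a real \emph{seed} $b$ with $|b|\le1/\lambda_{n_*}$. From now on only the levels $n\le n_*$ are present. We take $u(0)=\sum u_p(0)$ with $w_p(0)=w^0(0)$, except that
\[
w_p(0)=(1-ibe^{i\Omega t_{n_*}}\mu y_3)\,w^0(0)\quad\text{for }p=(n_*,0).
\]
The data for $\cA$ are those of the free wave $\sum\cA_n^g+(\phi^c,0)$, where
\[
\phi^c=\cos(t|\nabla|)(-\Delta)^{-1}|u(0)|^2=\frac{1_{|x|>t}}{4\pi|x|}*|u(0)|^2 .
\]
These data satisfy the constraints $\partial_t\phi+\Div\A=0$ and $\Delta\phi+\Div\partial_t\A+|u|^2=0$. The gauge transform
\begin{equation}\label{gauge}
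(u,\A)\mapsto(e^{-i\Delta^{-1}\Div\A}u,\,P\A)
\end{equation}
takes them to smooth data for \textbf{MS-C}. Transforming the smooth solution back as in \cite[Section 8]{NW05}, we get a smooth solution $(u,\cA)$ of \eqref{MSL} on $[0,1]$. It depends continuously on $b$, and $u(t)$ is a Schwartz function.

\section{Estimates for the packets}

We define the functions $w_p$ by mollified equations. Let $\sP$ be the convolution with an even smooth kernel of scale $1/\Lambda$ in $y_1$ and $1/(\nu\Lambda)$ in $y_\perp$. We take it compactly supported and such that $\sP$ reproduces polynomials of degree $\le k$. Let $\sQ=\sQ_1\sQ_\perp$, where $\sQ_1$ and $\sQ_\perp$ are even compactly supported mollifiers of scale $1$ in $y_1$ and $1/(\nu g^8)$ in $y_\perp$. Put
\begin{gather}
i\partial_tw_p=(H_j+2i\B_p\cdot\nabla+V_p)w_p,\label{wp}\\
\B_p=\chi\sP\A^\flat,\qquad V_p=\chi(\sP V^\flat-V_j^0)-\chi\sQ(v\cdot\ba),\notag\\
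\cA^\flat=\sum_n\cA_n^g+(\phi^c,0)+\sum_p\cA_p,\qquad\cA_p=\square^{-1}\bigl(\chi_p\cJ(u_p,\B_p)\bigr),\notag\\
a=(a_0,\ba)=\cA-\cA^\flat,\qquad r=u-\sum_pu_p .\notag
\end{gather}
Here $V^\flat$ is \eqref{V} with $\cA^\flat=(\phi^\flat,\A^\flat)$ in place of $\cA$. We call $\cA_p$ the \emph{wake} of $p$.

With $\cA$ given, this is a finite system whose coupling terms are smoothing and compactly supported. Iteration gives a unique local solution in the Schwartz class. It is continuous in $b$ and persists while the norms $|w_p|_k$ and $\|\B_p;C^k\|$ stay bounded. In this section and the next we work on an interval $[0,T]\subset[0,1]$ where the following holds.

\begin{assumption}
For every packet,

(1) $\|w_p^-\|_2\le\lambda^{-1/5}$;

(2) $\inf_{\gamma\in\R}|e^{i\gamma}w_p-w^0|_k\le\lambda^{-1/6}$ and $\|\B_p;C^k\|\le1$;

(3) $|\ba|\le\lambda^{-15}$ on the box of $p$.
\end{assumption}

By Sobolev's inequality, (2) implies
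\begin{equation}\label{sup}
|\cD^\alpha w_p|\lesssim\nu\la Y\ra^{|\alpha|+2-k}\qquad(|\alpha|\le k-2).
\end{equation}
Since $k\ge1/\varepsilon$, interpolation gives
\begin{equation}\label{interp}
\|w_p^-\|_2\le\kappa,\ \ \kappa\ge\lambda^{-1}\quad\Longrightarrow\quad|w_p^-|_{10}\preceq\kappa .
\end{equation}

\begin{lemma}\label{moving}
Let $f(t,y)$ be supported in $\operatorname{supp}\chi_p$, regard it as a function of $(t,x)$, and put $\Psi=\square^{-1}f$. Call $d=-y_1/\lambda$ the delay. Then $\Psi=0$ unless $d\ge-3\Lambda/\lambda$ and $|y_\perp|\le|d|+\varrho$. For $|\alpha|\le i$,
\[
|\cD^\alpha\Psi|\preceq\lambda^{-1}(|d|+\lambda^{-1})\sup_t\|f;C^{i+2}\|,\qquad
|\cD^\alpha\nabla_{t,x}\Psi|\preceq\lambda^{-1}\sup_t\|f;C^{i+2}\| .
\]
Let $1/\mu\lesssim d_0\preceq\lambda^{-1/4}$, $t-d_0\gtrsim1/\mu$ and $|d-d_0|\preceq\lambda^{-1}$. Then, together with its $\cD$-derivatives up to order $i$,
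\begin{equation}\label{2D}
\Psi=\lambda^{-1}W(d_0)\int f(t-d_0)\,dy_1+O^*(\lambda^{-7/4}M_f),
\end{equation}
where $M_f=\sup_t(\|f;C^{i+4}\|+\nu^{-2}\|\partial_tf;C^{i+2}\|)$ and $\partial_tf$ is taken at fixed $y$.
\end{lemma}

\begin{proof}
We have
\[
\Psi(t,y)=\int_0^t\Bigl[\frac{\sin\sigma|\nabla|}{|\nabla|}f(t-\sigma)\Bigr](y_1+\lambda\sigma,y_\perp)\,d\sigma .
\]
By the finite speed of propagation the integrand vanishes unless $|\sigma-d|\le3\Lambda/\lambda$ and $|y_\perp|\le\sigma+\varrho/2$. The $L^1$-norm of $\hat f$ is $O^*(\|f;C^2\|)$, and the symbol is at most $\sigma$. This gives the first assertions. For \eqref{2D} replace the operator by $W(d_0)$ and $f(t-\sigma)$ by $f(t-d_0)$. The two symbols differ by $O(|\sigma-d_0|+d_0^3\xi_1^2)$. So the integrand changes by $O^*((\lambda^{-1}+d_0^3+d_0\nu^2/\lambda)M_f)=O^*(\lambda^{-3/4}M_f)$.
\end{proof}

Put $\rho_p=\int\chi|w_p|^2dy_1$ and $Z_p=\mu\int y_3\rho_p\,dy_\perp$. For $p=(n,j)$ and $1\le l\le j$ put
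\[
V_{p,l}(t)=-m\lambda W(lD)\bigl(\rho_{n,j-l}(t-lD)-\psi^2\bigr)\quad\text{if }t\ge(K+1)D,
\]
and $V_{p,l}=0$ before. Let $V_p^\times$ be the contribution of the wakes of level $n+1$ to $-v\cdot\A^\flat$.

\begin{lemma}\label{pot}
\textup{(1)} $\A^\flat$ vanishes outside the tubes. On $\cT_n$ we have, in $C^{k-6}$, $\A^\flat=O^*(\lambda^{-1/2})$ and $\phi^\flat,\partial_t\phi^\flat=O^*(\lambda^{-1/4})$. The vector part of a wake and its time derivative are $O^*(\lambda^{-1/4})$ in $H^1\oplus L^2$.

\textup{(2)} $V_p^\times$ vanishes on the box unless $|t-t_n-jD|\preceq\lambda^{-3/4}$; we call this interval the window of $p$. We have
\[
V_p=\chi\sP\Bigl(\sum_{l=1}^jV_{p,l}+V_p^\times\Bigr)+V_p',\qquad\int_0^T\bigl(\|\chi\sP V_p^\times;C^k\|+\|V_p';C^k\|\bigr)dt\preceq\lambda^{-1/4},
\]
and $\nu\|\B_p;C^k\|+\|\Im V_p;C^k\|\preceq\lambda^{-1/4}$.

\textup{(3)} Let $\kappa\ge\lambda^{-1}$ bound $\|w_{n,i}^-\|_2$ on $[0,T]$ for all $i\le j$. Then
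\[
\int_0^T\bigl(\|(V_p')^-\|_\infty+\nu\|\B_p^-\|_\infty\bigr)dt\preceq\lambda^{-1/4}\kappa .
\]
\end{lemma}

\begin{proof}
The source of a wake is $m(1,v)f+m(0,f'+f'')$, where
\[
f=\chi|w|^2,\qquad f'=2\chi\Im\bar w\nabla w,\qquad f''=-2\B f .
\]
By \eqref{sup} these are of size $\nu^2$, $\nu^3$ and $\nu^2\|\B;C^k\|$. By Lemma \ref{moving} the wake and its first derivatives are $O^*(\lambda^{-3/4})$. They are supported in the tube, which has volume $O(\lambda)$. By Lemma \ref{geom}, $\phi^c$ and $\partial_t\phi^c$ are $O^*(\lambda^{-1/3})$ on $\cT_n$. With Lemma \ref{guide} this proves (1).

The mollifier gains six derivatives at the cost $\Lambda^6$. So in (2) it suffices to estimate $\cA^\flat$ in $C^{k-6}$ on the box, and the bounds for $\B_p$ and $\Im V_p$ follow from (1). Then \eqref{wp} shows that $M_f\preceq\nu^2$ for $i=k-6$. Next,
\[
\|\chi\sQ(v\cdot\ba);C^k\|\lesssim g^{8k}\lambda^{-14}\lesssim\lambda^{-5}.
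\]
At delays $O^*(\lambda^{-1/4})$, Lemma \ref{moving} shows that $f$, $f'$, $f''$ contribute $O^*(1)$, $O^*(\lambda^{-3/4})$, $O^*(\lambda^{-3/2})$ to $v\cdot\A^\flat$. At such delays a wake contributes $O^*(\lambda^{-1})$ to $\A^\flat$, and $O^*(\lambda^{-3/2})$ to the other three terms of \eqref{V}. We now go through the fields which meet the box of $p=(n,j)$.

(a) The guide of level $n$ contributes $F_0(jD-y_1/\lambda,y_\perp)=F_0(jD,y_\perp)+O^*(\lambda^{-1/4})$.

(b) The wakes of the packets $(n,i)$ with $i>j$ vanish on the box. The wake of $p$ itself has delay $O^*(\lambda^{-1})$ and contributes $O^*(\lambda^{-3/4})$.

(c) The packet $(n,j-l)$ has delay $lD+O^*(\lambda^{-1})$. By \eqref{2D} it contributes $-m\lambda W(lD)\rho_{n,j-l}(t-lD)+O^*(\lambda^{-1/2})$ for $t\ge(K+1)D$. For smaller $t$ this contribution and the corresponding term of $V_j^0$ are both $O^*(1)$, and $(K+1)D\preceq\lambda^{-1/4}$.

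(d) Among the other levels only $n\pm1$ meet $\cT_n$. Let $t^*$ be the time at which $x_p$ crosses the axis of such a level. On the box, the distance from that axis is at least $c\lambda\vartheta|t-t^*|-C\varrho$, while the variable $\tau$ of that level is $O(|t-t^*|+\varrho)$. By Lemmas \ref{guide} and \ref{moving}, its fields meet the box only for $|t-t^*|\preceq\lambda^{-3/4}$. During this time its guide contributes $O^*(\lambda^{1/2})$ and its wakes $O^*(1)$. The wakes of level $n-1$ vanish on the box, because their delay is less than $-c/\mu$.

Since $\sP V_j^0-V_j^0=O(\lambda^{-2})$ in $C^k$, this proves (2).

For (3) we take odd parts in the same estimates. The guides and $V_j^0$ are even. The odd part of $\phi^c$ comes from the seed only and is $O^*(\lambda^{-7/4})$. By \eqref{interp} and \eqref{wp}, the odd parts of $f$, $f'$ and $\partial_tf$ for a packet $(n,i)$ obey the previous bounds multiplied by $\kappa$. All remaining terms, including the contribution of level $n+1$ to $\nu\B_p$, have time integrals $O^*(\lambda^{-3/2})$ by the bounds above.
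\end{proof}

In the variable $z=\mu y_\perp$, the choice of $m$ and $D$ gives
\begin{equation}\label{kernel}
\frac{m\lambda}{2\pi}(l^2D^2-|y_\perp|^2)^{-1/2}=\frac{g^3}l+\frac{g|z|^2}{2l^3}+O\Bigl(\frac{\la z\ra^4}g\Bigr)\qquad(|z|\le3g/4).
\end{equation}
The derivatives of the error in $z$ obey the same bound. Note that $\psi$ has width $1/g$ in $z_2$ and width $1$ in $z_3$.

\begin{lemma}\label{multi}
Let $t\ge(K+1)D$, and put $Z=Z_{n,j-l}(t-lD)$ and $\tilde V=\sP V_{p,l}-gl^{-3}Z\mu y_3$. Then $\|\sP V_{p,l};C^k\|\preceq\lambda^{-1/6}$ and
\[
\bigl|\chi(\tilde V-V_{p,l}|_{y=0})w^0\bigr|_k\lesssim g^{-1}\lambda^{-1/6}.
\]
If $\|w^-_{n,j-l}(t-lD)\|_2\le\kappa$ and $\kappa\ge\lambda^{-1}$, then $\|V_{p,l}^-\|_\infty\preceq\kappa$ and $\|\chi\tilde V^-w^0\|_2\lesssim g^{-1}\kappa$.
\end{lemma}

\begin{proof}
Write $e^{i\gamma}w_{n,j-l}=w^0+d$ with $|d|_k\le\lambda^{-1/6}$. Then $\rho-\psi^2=\rho'+\rho''$, where $\rho'=2\Re\int\chi\bar w^0d\,dy_1$. The first bound follows as in Lemma \ref{pot}. In the same way $\rho''$ contributes $O^*(\lambda^{-1/3})$.

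By \eqref{wp} and Lemma \ref{pot}(2), $\|w\|_2^2=1+O^*(\lambda^{-1/4})$. Hence $\int\rho'=O^*(\lambda^{-1/4})$. Both $\rho'$ and $w^0$ contain the factor $\psi$. So we may restrict them smoothly to $|z|\le g/3$, at the cost of $O(e^{-cg^2})$, and insert \eqref{kernel}. Apart from a constant and the term containing $\int\rho'$, the quadratic part gives $gl^{-3}z\cdot\int z'\rho'$, where $z'$ is the variable of integration. Its $z_3$-component is the term subtracted in $\tilde V$. Its $z_2$-component gains $1/g$ from each of the two factors $\psi$. That component and the error in \eqref{kernel} therefore contribute $O(g^{-1}\|d\|_2)$. This proves the second bound.

The odd part is treated in the same way. We have $\rho^-=2\Re\int\chi\bar w^+w^-dy_1$, and replacing $w^+$ by $e^{-i\gamma}w^0$ costs $O^*(\lambda^{-1/6}\kappa)$ by \eqref{interp}.
\end{proof}

\begin{lemma}\label{prop}
The group $S_j(t)=e^{-itH_j}$ is uniformly bounded for $|\cdot|_k$ and $|\cdot|_{k+2}$ when $|t|\le1$. Moreover
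\begin{gather*}
|S_j(t-t')w^0(t')-w^0(t)|_k\preceq\lambda^{-1/2},\\
\|S_j(t-t')\mu y_3w^0(t')-e^{-i\Omega(t-t')}\mu y_3w^0(t)\|_2\lesssim g^{-1}.
\end{gather*}
\end{lemma}

\begin{proof}
Write $H_j=-\partial_1^2+H_\perp+U$. Here $H_\perp=-\Delta_\perp+\nu^4y_2^2+\mu^4y_3^2-\nu^2-\mu^2$, and $U(y_\perp)$ is $O^*(1)$ in $C^{2k}$ with $\la U\psi,\psi\ra=0$. Put $\mathsf N=1-\cD^2+|Y|^2+\nu^{-2}U$. Then $\|\mathsf N^{i/2}w\|_2\simeq|w|_i$ for even $i\le k+2$. As $\mathsf N$ commutes with $H_\perp+U$, the first assertion follows.

The functions $\psi$ and $y_3\psi$ belong to the simple eigenvalues $0$ and $\Omega$ of $H_\perp$, which are at distance at least $\Omega$ from the rest of the spectrum. The function $\tilde\psi=\psi-H_\perp^{-1}U\psi$ differs from $\psi$ by $O^*(\lambda^{-1/2})$, and $(H_\perp+U)\tilde\psi=O^*(\lambda^{-1/2})$. This gives the first estimate. The same argument applies to $y_3\psi$, with $\Omega$ shifted by the mean value of $U$ in this state. By \eqref{kernel} and the choice of $\gamma_j$, the terms in $z_3^2$ cancel in $U$. So for $|z|\le g/4$, $U$ is a function of $z_2$ plus $O(\la z\ra^4/g)$, and the shift is $O(1/g)$.
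\end{proof}

\begin{proposition}\label{packets}
Under Assumption A, $|w_p-w^0|_k\preceq\lambda^{-1/6}$, and \textup{A(2)} holds with its right-hand sides halved.
\end{proposition}

\begin{proof}
Let $\gamma(t)=\int_0^t\sum_lV_{p,l}|_{y=0}\,dt'=O^*(\lambda^{-1/6})$ and $d=e^{i\gamma}w_p-S_j(t)w^0(0)$. With $\mathsf L=2i\B_p\cdot\nabla+V_p-\gamma'$ we have
\[
i\partial_td=(H_j+\mathsf L)d+\mathsf LS_j(t)w^0(0).
\]
We estimate $\|\mathsf N^{k/2}d\|_2$ by the energy method. Since $\B_p$ is real, its derivative is bounded by
\[
C(1+\nu\|\B_p;C^k\|+\|V_p-\gamma';C^k\|)|d|_k+C|\mathsf LS_j(t)w^0(0)|_k .
\]
By Lemmas \ref{pot} and \ref{multi} the coefficient has a bounded time integral. By Lemmas \ref{pot}--\ref{prop}, the integral of the last term is $O(g^{-1}\lambda^{-1/6})+O^*(\sup|Z_{n,i}|+\lambda^{-1/4})$. By A(1), $|Z_{n,i}|\preceq\lambda^{-1/5}$. Hence $|d|_k\lesssim g^{-1}\lambda^{-1/6}$. The bound for $\B_p$ is in Lemma \ref{pot}.
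\end{proof}

\section{Estimates for the remainder}

The remainder $(r,a)$ has zero data and satisfies
\begin{equation}\label{rem}
\begin{gathered}
(i\partial_t+\Delta-\cM(\cA))r=F+\sum_pF_p(a),\\
\square a=G+\sum_pG_p(r,a)+\cJ(r,\A).
\end{gathered}
\end{equation}
Here
\begin{align*}
F_p(a)&=\bigl(\cM(\cA^\flat+a)-\cM(\cA^\flat)+\chi\sQ(v\cdot\ba)\bigr)u_p,\\
G&=\cJ\Bigl(\sum u_p,\A^\flat\Bigr)-\sum\chi_p\cJ(u_p,\B_p),\\
G_p(r,a)&=\Bigl(2\Re\bar u_pr,\ 2\Im(\bar u_p\nabla r+\bar r\nabla u_p)-4\A\Re\bar u_pr-2\ba\Re\bar u_p\sum_{p'}u_{p'}\Bigr),
\end{align*}
with $\A=\A^\flat+\ba$. The term $F$ is the sum over $p$ of
\[
\bigl(2i(\A^\flat-\B_p)\cdot\nabla+V^\flat-\chi\sP V^\flat-(1-\chi)V_j^0\bigr)w_p ,
\]
each multiplied by the factor which turns $w_p$ into $u_p$.

We use two norms, with $(\omega,M)=(\omega_1,80)$ and $(\omega_2,20)$:
\[
\|f\|_{(M)}=\sum_{|\alpha|\le M}\|\omega^{M-|\alpha|}\partial_x^\alpha f\|_2 .
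\]
We write $[f]_{(M)}$ for the same norm on a unit ball, or on a fixed multiple of it. Two norms are needed because a level which has delivered its signal later passes much closer to the origin than its speed. Then $\omega_1\gtrsim\lambda T$ fails on its boxes.

\begin{lemma}\label{trunc}
If $N$ is large, then $\|\la x\ra^{10}F\|_{(80)}+\|\la x\ra^{10}G\|_{(80)}\lesssim\lambda_0^{-2}$.
\end{lemma}

\begin{proof}
By Lemmas \ref{geom} and \ref{pot}, for $|\alpha|\le81$,
\begin{equation}\label{symb}
|\partial^\alpha\A^\flat|\lesssim\la x\ra^{(|\alpha|-1)\vee0},\qquad|\partial^\alpha\phi^\flat|+|\partial^\alpha\partial_t\phi^\flat|\lesssim\la x\ra^{|\alpha|}.
\end{equation}
On a box, the error of $\sP$ applied to $\A^\flat$ or $V^\flat$ is $O(\lambda\Lambda^{90-k})$ in $C^{81}$. Where $\chi_p\ne1$, \eqref{sup} gives the factor $\Lambda^{C-k}$ and decay in $y$. So each term which involves one packet is $O(\lambda^C\Lambda^{C-k})$, where $C$ is independent of $N$ and $\varepsilon$.

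The centres of two different packets of levels $n\le n'$ are always at distance at least $\lambda_{n'}^{1/3}$. For equal or consecutive levels this is because they pass any common point at times which differ by at least $c/\mu$. Hence their product obeys the same bound at level $n'$. Since $\Lambda^k\ge\lambda^N$ and $\Lambda\le\lambda$, all these terms are $O(\lambda^{-3})$ for large $N$, and they can be summed.
\end{proof}

\begin{proposition}\label{remainder}
Under Assumption A we have $r=r_1+r_2$ and $a=a_1+a_2$, with
\[
\|r_1\|_{(80)}+\|r_2\|_{(20)}+\sup[a_1]_{(80)}+\sup[a_2]_{(20)}\lesssim\lambda_0^{-2}.
\]
The time derivatives $\partial_ta_i$ obey the same bounds with $M-1$ in place of $M$. In particular $|r|+|a|\lesssim\lambda^{-17}$ on the boxes, and \textup{A(3)} holds with its right-hand side halved.
\end{proposition}

\begin{proof}
Let $(r_1,a_1)$ solve \eqref{rem} with $\cA=\cA^\flat+a_1$, and with the terms $F_p,G_p$ of level $n$ switched off for $t>t_{n-1}$. Put $(r_2,a_2)=(r,a)-(r_1,a_1)$. The estimates below lose no derivatives, so $(r_1,a_1)$ exists by the energy method as long as they hold. We argue by continuity. We assume that the quantities in the statement, and $[\partial_ta_{i,0}]_{(M)}$ for the scalar components $a_{i,0}$, are at most $\lambda_0^{-1}$.

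\emph{Step 1: linear estimates.} Sobolev's inequality gives
\begin{equation}\label{prod}
[ff']_{(M)}\lesssim\omega^{2-M}[f]_{(M)}[f']_{(M)}.
\end{equation}
The weights have bounded derivatives in $x$ and do not increase in $t$. Commute $\omega^{M-|\alpha|}\partial^\alpha$ with the Schr\"odinger operator of the system considered. By \eqref{symb}, \eqref{prod} and the reality of $\A$, a solution with zero data and right-hand side $f$ has norm $O(\int\|f\|_{(M)}dt)$. For the wave equation the local energy inequality gives
\begin{equation}\label{localenergy}
[\square^{-1}f]_{(M)}+[\nabla_{t,x}\square^{-1}f]_{(M)}\lesssim\int[f]_{(M)}dt .
\end{equation}

Whenever the terms of $p$ are present in a system, the weight of that system satisfies $\omega\gtrsim\lambda T$ on the box, by Lemma \ref{geom}. So \eqref{Tn} and \eqref{sup} give
\begin{equation}\label{up}
\omega^{-|\alpha|}|\partial^\alpha(\chi u_p)|\lesssim g\,m^{1/2}\nu\la y\ra^{-4}\qquad(|\alpha|\le M).
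\end{equation}
The function $(\nabla-iv/2)u_p$ obeys the same bound multiplied by $\nu$. The parts of $F_p$ and $G_p$ with the factor $1-\chi_p$, or with two different packets, have coefficients $O(\lambda^{-3}\la x\ra^{-10})$, as in Lemma \ref{trunc}. They are harmless, and we omit them.

\emph{Step 2: the fields of the first system.} We drop the index $1$ and put $\cE=\lambda_0^{-2}+\sup_t\|r\|_{(M)}$. The vector part of $G_p$ contains
\[
2\Im(\bar u_p\nabla r+\bar r\nabla u_p)=2v\Re\bar u_pr+2\nabla\Im\bar u_pr+4\Im\bar r(\nabla-iv/2)u_p .
\]
Write $\ba=\ba'+\ba''$, where $\square\ba'$ is the sum of the terms $2v\chi_p\Re\bar u_pr$ which are switched on. On a fixed ball $\int\la y\ra^{-4}dt\lesssim1/\lambda$. Hence \eqref{localenergy} and \eqref{up} give, on $\cT_n$,
\begin{gather*}
[\ba']_{(M)}+[\nabla_{t,x}\ba']_{(M)}\lesssim g\,m^{1/2}\nu\,\cE,\\
[\ba'']_{(M)}+[a_0]_{(M)}+[\partial_ta_0]_{(M)}\preceq\lambda^{-1}m^{1/2}\nu^2\cE .
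\end{gather*}
For the gradient term we used the second half of \eqref{localenergy}. The term $\Im\bar r\nabla r$ has only $M-1$ derivatives, which suffices for $[\ba'']_{(M)}$. By \eqref{prod} and Lemma \ref{trunc}, the terms $\cJ(r,\A)$ and $G$ carry a spare factor $\la x\ra^{-10}$, which is $O(\lambda^{-3})$ on $\cT_n$. Off the tubes all these norms are $O(\cE)$.

\emph{Step 3: the forcing.} By Step 2 and \eqref{up}, all terms of $F_p$ are $O^*(m\nu^3\cE)=O^*(\lambda^{-1/2}\cE)$ in $\|\cdot\|_{(M)}$, with the exception of
\[
-\chi(1-\sQ)(v\cdot\ba')u_p=-\chi(1-\sQ_\perp)(v\cdot\ba')u_p-\chi(v\cdot\nabla\zeta)u_p .
\]
Here $\zeta=\mathsf K\sQ_\perp(e\cdot\ba')$, and $1-\sQ_1=\partial_1\mathsf K$ with $\mathsf K$ a convolution in $y_1$ whose kernel is bounded and compactly supported. The first term on the right is at most a constant times
\[
\lambda(\nu g^8)^{-1}(g\,m^{1/2}\nu)^2\cE=m\lambda\nu g^{-6}\cE\simeq g^{-1}\cE .
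\]
The second is removed by the substitution $r\to r-i\chi\zeta u_p$, on the time interval where $F_p$ is present. Indeed, $(\partial_t+v\cdot\nabla)\chi=0$, so the substitution adds $\chi(v\cdot\nabla\zeta)u_p$ to the right-hand side. The other terms which it adds are of the form
\[
\chi(\partial_t\zeta)u_p,\quad\Delta(\chi\zeta)u_p,\quad\nabla(\chi\zeta)\cdot(\nabla-iv/2-i\A)u_p,\quad\chi\zeta(i\partial_t+\Delta-\cM(\cA))u_p ,
\]
where $\partial_t$ is taken at fixed $x$. Up to two derivatives of $\zeta$ cost at most $(\nu g^8)^2$ and one derivative of $\ba'$. The last term is of higher order by \eqref{prod}. So these terms, and $\chi\zeta u_p$ itself, are $O^*(m\nu^4\cE)=O^*(\lambda^{-1/4}\cE)$. Summing over the packets we get
\[
\cE\lesssim\lambda_0^{-2}+\sum_ng_n^{-1}\cE ,
\]
and hence $\cE\lesssim\lambda_0^{-2}$.

\emph{Step 4: the second system.} Subtract the equations. The terms of $F_p$ and $G_p$ which contain $(r_2,a_2)$ are estimated as in Steps 2 and 3, with $(\omega_2,20)$. This is allowed at all times by Lemma \ref{geom}(2). There are two further kinds of terms.

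The first kind consists of $F_p(a_1)$ and $G_p(r_1,a_1)$ for $t>t_{n-1}$. On the box $\omega_2\lesssim\lambda$ and $\omega_1\ge\lambda^{1/3}$. Hence these terms are $O(\lambda^{22}\lambda^{-80/3})=O(\lambda^{-4})$ in $\|\cdot\|_{(20)}$, and they contribute $O(\lambda_0^{-2})$ in total.

The second kind consists of products of $r_2$ or $a_2$ with $r_1$ or $a_1$. The derivatives of $r_1$ and $a_1$ up to order $22$ are $O(\lambda_0^{-1}\la x\ra^{-50})$. In $\bar r_1\nabla r_2$ we move the derivative as in Step 2. These terms are then absorbed. Thus $\|r_2\|_{(20)}\lesssim\lambda_0^{-2}$, and the bounds for $a_2$ follow.

This closes the continuity argument. The pointwise bound follows from Sobolev's inequality and Lemma \ref{geom}.
\end{proof}

Let $T^*=T^*(b)$ be the largest time in $(0,1]$ up to which A(1) holds. By Propositions \ref{packets} and \ref{remainder} and continuity, all of Assumption A holds on $[0,T^*]$.

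\section{Non-uniqueness for $s<5/8$}

We now follow the odd part $o_p=w_p^-$ on $[0,T^*]$. It satisfies
\begin{equation}\label{odd}
i\partial_to_p=(H_j+2i\B_p^+\cdot\nabla+V_p^+)o_p+(2i\B_p^-\cdot\nabla+V_p^-)w_p^+ .
\end{equation}
We begin with the kick which level $n+1$ gives to level $n$. Let $\sigma_i(y_3)=\int\rho_{n+1,i}^-dy_2$, taken at the time when the packet $(n+1,i)$ passes $q_{n+1}$. Put
\begin{gather*}
d_{ij}=\mu_n^{-1}+(K-i)D_{n+1}+jD_n,\qquad c_n=\tfrac12m_{n+1}\cot(\vartheta_n-\vartheta_{n+1})\simeq g^{1/4-K},\\
\Phi_{ij}(y_3)=-c_n\int_{y_3-d_{ij}}^{y_3+d_{ij}}\sigma_i .
\end{gather*}

\begin{lemma}\label{kick}
Let $p=(n,j)$, and suppose that $\|o_{n+1,i}\|_2\preceq\lambda^{-1/4}$ for all $i$. Then $\int\|\chi(V_p^\times)^-;C^2\|dt\preceq\lambda^{-1}$. For $t$ after the window of $p$,
\[
\int_0^tS_j(t-t')\,\chi\sP(V_p^\times)^-w_p^+\,dt'=\delta_{j0}\,S_0(t-t_n)\Phi_{K0}w^0(t_n)+O^*(\lambda^{-7/6})\quad\text{in }L^2 .
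\]
\end{lemma}

\begin{proof}
The window has length $O^*(\lambda^{-3/4})$. In it $(V_p^\times)^-=O^*(\lambda^{-1/4})$ on the box, by Lemma \ref{moving} and \eqref{interp}. This gives the first bound. Next we drop $\chi\sP$, and we freeze $S_j(t-t')$ and $w_p^+$ at the centre of the window. We also replace $w_p^+$ by $w^0$. The relative error is $O^*(\nu^2\lambda^{-3/4}+\lambda^{-1/6})$.

In the window the delay of the packet $(n+1,i)$ is $d_{ij}+O^*(\lambda^{-3/4})$. By \eqref{2D} this packet contributes
\[
-m_{n+1}\lambda_n\cos(\vartheta_n-\vartheta_{n+1})\,W(d_{ij})\rho^-_{n+1,i}+O^*(\lambda^{-1/2}),
\]
where $\rho_{n+1,i}$ is frozen at the time when it passes $q_{n+1}$. At fixed $y$, the second coordinate of level $n+1$ increases at the rate $\lambda_n\sin(\vartheta_n-\vartheta_{n+1})$. The integral of a two-dimensional wave over one variable is a one-dimensional wave. By d'Alembert's formula the time integral is therefore $\Phi_{ij}+O^*(\lambda^{-5/4})$.

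If $(i,j)\ne(K,0)$, then $d_{ij}\gtrsim g/\mu$. Since $\sigma_i$ is odd, for $|y_3|\le d_{ij}/2$ the function $\Phi_{ij}$ depends only on the values of $\sigma_i$ at distance at least $d_{ij}/2$ from $0$. There the Gaussian is negligible. So this part of $\sigma_i$ has $L^1$-norm $O^*(\lambda^{-1/6-1/4})$, by Proposition \ref{packets}. For $|y_3|\ge d_{ij}/2$ the factor $w^0$ is negligible. Hence $\|\Phi_{ij}w^0\|_2\preceq\lambda^{-7/6}$.
\end{proof}

For $n<n_*$ and $T^*\ge t_n-1/\mu_n$ we define the real number
\[
b_n=2\int\Phi_{K0}\,\mu y_3\,\psi^2\,dy_\perp ,
\]
and we put $b_{n_*}=b$. We call level $n_*$ \emph{regular}. A level $n<n_*$ is regular if level $n+1$ is regular, $b_n$ is defined, and $|b_n|\le1/\lambda_n$. Put
\[
\beta_j(t)=-ib_n\,e^{-i\Omega(t-t_n-jD)}\frac{(-ig(t-t_n)/2)^j}{j!}\quad(t>t_n),\qquad\beta_j(t)=0\quad(t\le t_n).
\]
For $n=n_*$ we use the first formula for all $t\ge0$, with $(-igt/2)^j$ in the numerator.

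\begin{proposition}\label{amp}
Let level $n$ be regular.

\textup{(1)} On $[0,T^*]$ we have $\|o_{n,j}\|_2\preceq g^j\lambda^{-1}$. Outside the window of $(n,j)$,
\begin{gather*}
\|o_{n,j}\|_2\lesssim g^j\lambda^{-1},\qquad Z_{n,j}=\Re\beta_j+O(g^{j-1}\lambda^{-1}),\\
\|o_{n,j}-\beta_j\mu y_3w^0\|_2\lesssim g^{j-1}\lambda^{-1}\quad\text{if }j\ge1 .
\end{gather*}

\textup{(2)} If $n=0$, then $T^*=1$. If $n\ge1$, then $b_{n-1}$ is defined and
\begin{equation}\label{rec}
\begin{gathered}
b_{n-1}=-\Theta_nb_n+O(g^{-3/4}\lambda^{-1}),\\
\|\Phi_{K0}\|_\infty\lesssim|b_{n-1}|+g^{-3/4}\lambda^{-1}.
\end{gathered}
\end{equation}
Here $\Theta_n\gtrsim g^{1/8}$ is independent of $b$, and $\Phi_{K0}$ is the kick given to level $n-1$.
\end{proposition}

\begin{proof}
We use downward induction on $n$ and, for fixed $n$, upward induction on $j$. The hypothesis of Lemma \ref{kick} holds because $g^K\lambda^{-1}\preceq\lambda^{-1/4}$.

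(1) Apply the $L^2$ energy inequality to \eqref{odd}, and use Lemmas \ref{pot}(3), \ref{multi} and \ref{kick}. The term $\lambda^{-1/4}\sup\|o_{n,j}\|_2$ is absorbed, and we get $\|o_{n,j}\|_2\preceq g^j\lambda^{-1}$. The windows of the earlier packets contribute to time integrals only with a factor $O^*(\lambda^{-3/4})$. So the exponent $c$ in this bound does not grow with $j$.

Now use Duhamel's formula for $S_j$. By Lemmas \ref{pot} and \ref{multi} and \eqref{interp}, the terms with $\B_p^\pm$, $V_p^+$ and $(V_p')^-$ contribute $O^*(\lambda^{-1/6}g^j\lambda^{-1})$. So does the replacement of $w_p^+$ by $w^0$. Up to the same error,
\begin{equation}\label{Z}
Z_{n,j}=2\Re\la o_{n,j},\mu y_3w^0\ra,\qquad2\|\mu y_3w^0\|_2^2=1 .
\end{equation}

Let $j=0$ and $n<n_*$. Before the window $o_{n,0}=O^*(\lambda^{-7/6})$. After it, Lemma \ref{kick} gives
\[
o_{n,0}=-iS_0(t-t_n)\Phi_{K0}w^0(t_n)+O^*(\lambda^{-7/6}).
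\]
By \eqref{rec} for level $n+1$ we have $\|\Phi_{K0}\|_\infty\lesssim\lambda^{-1}$. The formula for $Z_{n,0}$ follows from \eqref{Z}, the unitarity of $S_0$ and Lemma \ref{prop}. For $n=n_*$ it follows in the same way from the initial datum.

Let $j\ge1$. By Lemma \ref{multi} and the induction hypothesis, the packets $j-l$ with $l\ge2$ contribute $O(g^{j-1}\lambda^{-1})$. By Lemmas \ref{multi} and \ref{prop} we are left with
\[
o_{n,j}(t)=-ig\int_0^te^{-i\Omega(t-t')}\Re\beta_{j-1}(t'-D)\,dt'\;\mu y_3w^0(t)+O(g^{j-1}\lambda^{-1}).
\]
Write $\Re\beta_{j-1}=(\beta_{j-1}+\bar\beta_{j-1})/2$. The first part is resonant and gives $\beta_j(t)$, up to $O(Dg^j\lambda^{-1})$. The second oscillates with frequency $2\Omega$ and gives $O(g^j\lambda^{-1}/\Omega)$. Together with \eqref{Z} this proves (1).

(2) By (1), the levels $\ge n$ satisfy A(1) with room to spare on $[0,T^*]$. So does every level $n'<n$ up to the time $t_{n'}-1/\mu_{n'}$. Indeed, it has not yet reached its windows, and the proof of (1) applies with $b_{n'}$ replaced by $0$. Hence $T^*=1$ if $n=0$, and $T^*\ge t_{n-1}-1/\mu_{n-1}$ if $n\ge1$.

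The packet $(n,K)$ passes $q_n$ at the time $t=t_n+T_n+KD$. Since $\Omega T_n\in2\pi\mathbf Z$ and $(-i)^{K+1}=1$, at that time
\begin{equation}\label{Gn}
\beta_K=G_nb_n,\qquad G_n\simeq(gT_n)^K ,
\end{equation}
where $G_n>0$ is independent of $b$. Let $\sigma^0=\mu\pi^{-1/2}e^{-\mu^2y_3^2}$. By (1),
\[
\sigma_K=-G_nb_n\,\mu^{-1}\partial_3\sigma^0+O(g^{K-1}\lambda^{-1})\quad\text{in }L^1(\R).
\]
Therefore, with $d=1/\mu_{n-1}$,
\[
\Phi_{K0}=c_{n-1}G_nb_n\,\mu^{-1}\bigl(\sigma^0(y_3+d)-\sigma^0(y_3-d)\bigr)+O(g^{-3/4}\lambda^{-1})
\]
uniformly in $y_3$. The bracket has the sign of $-y_3$, and $\mu_n/\mu_{n-1}$ is a fixed number. This gives \eqref{rec} with $\Theta_n\simeq c_{n-1}G_n\simeq g^{1/4}T_n^K$. By \eqref{Tn}, $\Theta_n\gtrsim g^{1/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Choice of the seed.} Fix $n_*$. We claim that for each $n\le n_*$ there is a closed interval $I_n$ of seeds on which level $n$ is regular, and at whose endpoints $b_n$ takes the two values $\pm1/\lambda_n$. For $n=n_*$ this is trivial. Suppose that it holds for some $n\ge1$. Then $b_{n-1}$ is defined and continuous on $I_n$. By \eqref{rec}, at the endpoints it has opposite signs and modulus larger than $1/\lambda_{n-1}$. So $I_n$ contains a suitable interval $I_{n-1}$.

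On $I_0$ we have $T^*=1$. For $p=(0,K)$ consider the gauge invariant quantity
\[
\ell=m_0^{-1}\int\chi_p\,\mu_0y_3\,|u(t_0+T_0+KD_0)|^2\,dx .
\]
By Propositions \ref{remainder} and \ref{amp} and \eqref{Gn}, $\ell=G_0b_0+O(g_0^{K-1}\lambda_0^{-1})$, where $G_0\simeq g_0^K$. Put $\ell_*=G_0/(2\lambda_0)$; it does not depend on $n_*$. For every $\ell_0\in[-\ell_*,\ell_*]$ and every $n_*$ we can then choose a seed in $I_0$ with $\ell=\ell_0$.

\emph{Passage to the limit.} Fix $\ell_0$ and let $n_*\to\infty$. We have
\[
\|u_p;H^s\|\lesssim m^{1/2}\lambda^s\preceq\lambda^{s-5/8}.
\]
For small $\varepsilon$ this is summable over the packets. The guides and the wakes are summable in $H^1\oplus L^2$, by Lemmas \ref{guide} and \ref{pot}. The guides do not depend on $n_*$. For fixed $p$, the functions $u_p$ and $\cA_p$ are bounded in weighted Sobolev spaces of high order, uniformly in $n_*$. So are $r$ and $a$, by Proposition \ref{remainder}. Their equations show that they are equicontinuous in time. By the Ascoli-Arzel\`a theorem, a subsequence of $(u,\A,\partial_t\A)$ converges in $C([0,1];H^s\oplus H^1\oplus L^2)$. The limit is arbitrarily small if $\lambda_0$ is large. Its initial value does not depend on $\ell_0$, because the seeds tend to zero.

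For $\A\in H^1$ the function $\Delta^{-1}\Div\A$ is bounded and its gradient is in $L^3$. Hence \eqref{gauge} is continuous on $H^s\oplus H^1$. It turns our sequence into a sequence of smooth solutions of \textbf{MS-C} which converges in $C([0,1];X^{s,1})$. As $s>1/2$, the limit solves \textbf{MS-C}. Its datum does not depend on $\ell_0$, and its charge density satisfies $\ell=\ell_0$. This proves the first two assertions.

Finally take two of these solutions, and let $t_*<1$ be the last time up to which they coincide. At $t_*$ they have the same small datum. They are limits of smooth solutions, and they differ on $[t_*,t_*+T]\cap[0,1]$ for every $T>0$. This proves the last assertion.
\end{proof}

\end{document}
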